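# Coulomb scattering of arbitrarily many infraparticles in the massless Nelson model at arbitrary coupling

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct isometric modified wave operators for the massless Nelson model with an ultraviolet cutoff and no infrared cutoff. They describe any number of electrons (infraparticles), atoms and photons. The coupling constants are arbitrary, and the electron momenta range over all of $\mathbb R^3$. We identify the asymptotic velocities, the asymptotic photon field and the action of space-time translations. The main spectral input is a non-perturbative gap estimate, proved by a quantitative Perron–Frobenius argument.

## 1. Introduction

Following Dybalski and Pizzo, we call a massive particle of the Nelson model an *electron* if its form factor is infrared singular, and an *atom* if it is infrared regular. To our knowledge, the best previous results are the following.

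* **One electron.** Building on Fröhlich [8], Pizzo [12] constructed scattering states of one electron and photons at weak coupling and small momenta. Beaud, Dybalski and Graf [1] gave a simpler construction of the one-electron states, for weak coupling and $|p|<1/3$.
* **Two massive particles.** Dybalski and Pizzo constructed scattering states of two atoms [6] at weak coupling. In [7] they treated one atom and one electron, for weak coupling and $|p|<1/3$, and proved that the scalar products factorize. They left the case of two electrons open.
* **More particles.** Dybalski [5] derived a formula for $N$ electrons by partly heuristic arguments. The survey [4] lists even the case of arbitrarily many atoms as not yet treated.
* **Arbitrary coupling.** Hasler, Hinrichs and Siebert [9] proved by compactness that dressed one-electron ground states exist for almost every $|p|<1$. They did not construct scattering states.

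Theorem 2 below improves the main theorem of [7] in three directions.

1. It allows any number of electrons, atoms and photons. In particular, it solves the two-electron problem.
2. It holds for all coupling constants. This is new even for one electron.
3. It holds for all square-integrable wave functions, with no restriction on the electron momenta. Atom momenta range over the maximal ball of subluminal velocities, which contains $\{|p|<1\}$.

As suggested in [7], we use approximating vectors of Dollard type [3] without an infrared cutoff. We do not compare their limits vector by vector with those of [7], and we do not address asymptotic completeness.

**Method.** For $t\in[2^n,2^{n+1}]$ we split the field at frequency $\sigma=n2^{-n}$. Photons above $\sigma$ dress the individual particles, and these dressings are well separated because $\sigma t\to\infty$. Photons below $\sigma$ see the particles as classical sources, and produce the Coulomb phase. We need spectral information only outside a set of momenta of measure $O(n^{-4})$. Convexity and positivity provide this information at every coupling.

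We use several known ideas: Fröhlich's positivity cone and pull-through formula [8], Pizzo's velocity cells and comparison of successive cutoffs [12], photon localization [2], position-space modifiers [16], and convexity as a substitute for regularity [9]. Section 4 adapts the Gaussian-mixture method for the polaron [11, 13]. Section 5.5 is in the spirit of [15].

## 2. Model and results

Let $\mathcal F$ be the bosonic Fock space over $\mathfrak h=L^2(\mathbb R^3,dk)$, with vacuum $\Omega$ and number operator $\mathcal N$. Put
$$\omega=|k|,\quad H_f=d\Gamma(\omega),\quad P_f=d\Gamma(k),\quad \Phi(g)=a^*(g)+a(g),\quad W(g)=e^{a^*(g)-a(g)}.$$
The photon position is $y=i\nabla_k$, and $g_t=e^{-it\omega}g$.

Let $\chi\in C_c^\infty(\mathbb R^3)$ be radial, nonincreasing in $|k|$, equal to $1$ near $0$, and supported in $|k|\le\kappa$. For $j=1,\dots,N$ let
$$v_j(k)=\lambda_j\frac{\chi(k)|k|^{\alpha_j}}{\sqrt{2|k|}},\qquad \lambda_j\in\mathbb R\setminus\{0\},\quad 0\le\alpha_j\le\tfrac12 .$$
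Particle $j$ is an electron if $\alpha_j=0$ and an atom otherwise. On $\mathcal H=L^2(\mathbb R^{3N};\mathcal F)$ the Hamiltonian is
$$H=-\tfrac12\Delta_x+H_f-\Phi(v[x]),\qquad v[x]=\sum_jv_je^{-ik\cdot x_j}.$$
It is self-adjoint on $D(-\Delta_x+H_f)$ and commutes with $P=P_f-i\sum_j\nabla_{x_j}$. This is the model of [7], up to the sign convention for $\lambda_j$.

### 2.1 One particle

We drop the index $j$. The fiber Hamiltonian and the bottom of its spectrum are
$$H(p)=\tfrac12(p-P_f)^2+H_f-\Phi(v),\qquad E(p)=\inf\operatorname{spec}H(p).$$
The function $E$ is radial. The function $p^2/2-E(p)$ is convex, being a supremum of affine functions. Define
$$S=\{|p|<R_*\},\qquad R_*=\sup\Big\{R:\ \operatorname*{ess\,sup}_{|p|<R}|\nabla E(p)|<1\Big\}.$$

Fix a smooth radial function $0\le\eta\le1$ with $\eta=0$ for $|k|\le1$ and $\eta=1$ for $|k|\ge2$. Put $\eta_\sigma(k)=\eta(k/\sigma)$ and $v^\sigma=\eta_\sigma v$. Let $H_\sigma(p)$ be $H(p)$ with $v$ replaced by $v^\sigma$. It is reduced by the Fock space $\mathcal F_\sigma\subset\mathcal F$ over $L^2(|k|\ge\sigma)$. Unless stated otherwise we consider it on $\mathcal F_\sigma$, and $E_\sigma(p)$ is the bottom of its spectrum there. For $|u|<1$ put
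$$f_u=\frac{v}{\omega-k\cdot u},\qquad f_u^\sigma=\eta_\sigma f_u,\qquad \Lambda(u)=\int vf_u\,dk,\qquad \Lambda^\sigma(u)=\int v^\sigma f^\sigma_u\,dk .$$

**Theorem 1.** *For every coupling constant the following hold.*

*(a) $E$ is strictly increasing in $|p|$, and $R_*\ge1$. For an electron, $S=\mathbb R^3$.*

*(b) For almost every $p\in S$ and all sufficiently small $\sigma$, the operator $H_\sigma(p)$ has a unique normalized ground state $\psi_\sigma(p)$ with $\langle\Omega,\psi_\sigma(p)\rangle>0$. The following limit exists in norm:*
$$\phi(p)=\lim_{\sigma\to0}W\big(-f^\sigma_{\nabla E(p)}\big)\psi_\sigma(p).$$

### 2.2 Many particles

Put $\mathbf S=S_1\times\dots\times S_N$ and $\mathcal E(p)=\sum_jE_j(p_j)$. The approximating vectors have three ingredients.

*Independent dressed particles.* Give each particle its own copy of the field, using $\mathcal F^{\otimes N}=\mathcal F(\mathfrak h^N)$. On $L^2(\mathbb R^{3N};\mathcal F^{\otimes N})$ define the unitary
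$$(\mathcal U\Xi)(x)=\Big(\bigotimes_je^{-ix_j\cdot P_f}\Big)(2\pi)^{-3N/2}\int e^{ip\cdot x}\,\Xi(p)\,dp .$$
For $h\in L^2(\mathbf S)$ set $Y_th=\mathcal U\big[h\,e^{-it\mathcal E}\bigotimes_j\phi_j(p_j)\big]$.

*Merging the fields.* Let $A_j(x)=\{y:|y-x_j|<|y-x_i|\text{ for all }i\neq j\}$. Define the contraction
$$I_x:\mathfrak h^N\to\mathfrak h,\qquad I_x(g_1,\dots,g_N)=\sum_j1_{A_j(x)}(y)\,g_j .$$

*The Dollard modifier.* For $u=(u_1,\dots,u_N)$ with all $|u_j|<1$, write $f_{j,u}=v_j/(\omega-k\cdot u_j)$ and $\mathbf f_u=\sum_jf_{j,u}$. Put
$$F_t(u)=\sum_jf_{j,u}\big(e^{-itk\cdot u_j}-e^{-it\omega}\big)\in\mathfrak h,$$
$$\theta_t(u)=\int_0^t\Big(\operatorname{Re}\langle v[su],F_s(u)\rangle-\sum_j\Lambda_j(u_j)\Big)ds,\qquad D_t(u)=e^{i\theta_t(u)}W(F_t(u)).$$
For all other $u$ put $D_t(u)=1$.

For $h\in L^2(\mathbf S)$ and $g\in\mathfrak h$ the approximating vector is
$$\Psi_t(h,g)(x)=D_t(x/t)\,W(g_t)\,\Gamma(I_x)\,(Y_th)(x).\tag{2.1}$$
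Clearly $\|\Psi_t(h,g)\|\le\|h\|$.

**Theorem 2.** *Let $N\geq 1$ and the coupling constants be arbitrary. For all $h\in L^2(\mathbf S)$ and $g\in\mathfrak h$ the limit*
$$\mathcal W^+\big(h\otimes W(g)\Omega\big)=\lim_{t\to\infty}e^{itH}\Psi_t(h,g)$$
*exists in norm. These limits define a linear isometry $\mathcal W^+:L^2(\mathbf S;\mathcal F)\to\mathcal H$. With $u=\nabla\mathcal E(p)$, the following hold, the limits being strong.*

*(i) For bounded continuous $\varphi$,*
$$e^{itH}\varphi(x/t)e^{-itH}\,\mathcal W^+\to\mathcal W^+\varphi(u).$$

*(ii) For $g\in C_c^\infty(\mathbb R^3\setminus\{0\})$,*
$$e^{itH}W(g_t)e^{-itH}\,\mathcal W^+\to\mathcal W^+e^{2i\operatorname{Im}\langle g,\mathbf f_u\rangle}W(g).$$

*(iii) For $s\in\mathbb R$, $a\in\mathbb R^3$ and $\tau=e^{-is\omega+ia\cdot k}$,*
$$e^{-isH+ia\cdot P}\,\mathcal W^+=\mathcal W^+\,e^{-is\mathcal E(p)+ia\cdot\sum_jp_j}\;e^{i\int\mathbf f_u^2\operatorname{Im}\tau\,dk}\;W\big((1-\tau)\mathbf f_u\big)\,\Gamma(\tau).$$

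**Remarks.**

1. For one atom and one electron, with $g=0$ and $h=h_1\otimes h_2$, isometry is the clustering property of [7].
2. By (ii), the outgoing annihilation operators are $a(k)-\mathbf f_u(k)$. By (iii), the energy and momentum are those of $N$ free particles plus those of this free field.
3. Formula (2.1) is covariant under permutations of identical particles. So the theorem includes Bose and Fermi statistics. Incoming states are obtained by time reversal.
4. Evaluating the Fourier integrals in (3.6) below shows that, up to a term that converges as $t\to\infty$,
$$\theta_t(u)=\log t\sum_{i<j\ \text{electrons}}\frac{2\pi^2\lambda_i\lambda_j}{\sqrt{|u_i-u_j|^2-|u_i\times u_j|^2}} .$$
This is the Coulomb phase. The proofs do not use this formula.

## 3. Tools

We use the standard relations
$$W(f)W(g)=e^{-i\operatorname{Im}\langle f,g\rangle}W(f+g),\tag{3.1}$$
$$\|(W(f)-W(g))\xi\|\le\|f-g\|\big(\|f\|\,\|\xi\|+2\|(\mathcal N+1)^{1/2}\xi\|\big).\tag{3.2}$$
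For a contraction $J$ and an orthogonal projection $Q$,
$$\Gamma(J)a^*(f)=a^*(Jf)\Gamma(J),\quad a(f)\Gamma(J)=\Gamma(J)a(J^*f),\quad 1-\Gamma(Q)\le d\Gamma(1-Q).\tag{3.3}$$
In particular, $\Gamma(J)W(f)=W(Jf)\Gamma(J)$ whenever $J^*Jf=f$.

We identify $\mathcal F$ with $L^2(dX)$, where $X$ runs over finite subsets of $\mathbb R^3$ and $dX=\sum_m\frac1{m!}dk_1\cdots dk_m$. Then $(a(k)\xi)(X)=\xi(X\cup\{k\})$. The operators $H_f$ and $P_f$ act by multiplication. If $w\ge0$, then $a(w)$ and $a^*(w)$ preserve positivity, and $W(w)\Omega\ge0$.

A *symbol of order $\mu$* is a smooth function $s$ on $\mathbb R^3\setminus\{0\}$, possibly with values in a Hilbert space, that has bounded support and satisfies $\|\partial^\alpha s(k)\|\le C_\alpha|k|^{\mu-|\alpha|}$. Thus $v$ and $v^\sigma$ have order $-1/2$, while $f_u$ and $f_u^\sigma$ have order $-3/2$. These bounds are uniform in $\sigma$ and locally uniform in $u$, and they also hold for $u$-derivatives.

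**Lemma 3.** *Let $\sigma t\ge1$.*

*(a) Let $s$ have order $\mu-3$ with $\mu>0$. Let $\varphi$ be real, homogeneous of degree one and smooth away from $0$, with $|\nabla\varphi|\ge c>0$. Then*
$$\Big|\int se^{it\varphi}dk\Big|\le Ct^{-\mu}.\tag{3.4}$$
*If $s$ vanishes for $|k|<\sigma$, the bound improves to $C_mt^{-\mu}(\sigma t)^{-m}$ for every $m$.*

*(b) Let $s$ have order $\mu-3/2$ with $\mu\in\{0,1\}$, and vanish for $|k|<\sigma$. Then for $\delta>0$ and every $m$,*
$$\|1_{|y|>\delta t}\,s\|_{L^2}\le C_{m,\delta}\,t^{-\mu}(\sigma t)^{-m}.\tag{3.5}$$

*Proof.* (a) Use a smooth dyadic partition of unity. After rescaling and integration by parts, the shell $|k|\sim r$ contributes at most $C_lr^\mu(1+rt)^{-l}$, for any $l$. Sum over the shells.

(b) For $l\ge2$ the left side is at most $C(\delta t)^{-l}\|\nabla^ls\|_{L^2}\le Ct^{-l}\sigma^{\mu-l}$. ∎

Let $\mathcal O=\{u:\ |u_j|<1,\ u_i\ne u_j\text{ for }i\neq j\}$. By definition,
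$$\dot\theta_t(u)=\sum_{i\ne j}\int v_if_{j,u}\cos\big(tk\cdot(u_i-u_j)\big)dk-\sum_{i,j}\int v_if_{j,u}\cos\big(t(\omega-k\cdot u_i)\big)dk .\tag{3.6}$$
A $u$-derivative of a cosine produces a factor $tk$. So (3.4) shows that both $\dot\theta_t$ and $\nabla_u\dot\theta_t$ are $O(1/t)$. Consequently, for $t\ge2$ and $g\in C_c^\infty(\mathbb R^3\setminus\{0\})$, locally uniformly on $\mathcal O$,
$$|\dot\theta_t|\le C/t,\qquad|\nabla_u\theta_t|\le C\log t,\qquad\|F_t(u)\|^2\le C\log t,\qquad\langle F_t(u),g_t\rangle=-\langle\mathbf f_u,g\rangle+O(1/t).\tag{3.7}$$
The third bound follows from $\int_{|k|\le\kappa}|k|^{-3}\min(1,t|k|)^2dk\le C\log t$, and the fourth from (3.4).

## 4. Strict monotonicity of the energy

In Sections 4 and 5 there is one particle. Conjugating with $(-1)^{\mathcal N}$ if necessary, we assume $v\ge0$. Note that $v$ is nonincreasing in $|k|$.

**Lemma 4.** *If $|p|\le|p'|$, then*
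$$E(p')-E(p)\ge\frac{|p'|^2-|p|^2}{2\big(1+|p'|^2+7\|\omega^{-1/2}v\|^2\big)}.$$

*Proof.* Replacing $v$ by $v+\epsilon e^{-k^2}$ and letting $\epsilon\to0$ at the end, we may assume $v>0$. Put $Z_t(p)=\langle\Omega,e^{-tH(p)}\Omega\rangle$.

The Dyson expansion in $\Phi(v)$ shows that $e^{-tH(p)}$ preserves positivity and that $e^{-H(p)}\Omega>0$. Hence the vectors $\xi$ with $|\xi|\le Ce^{-H(p)}\Omega$ for some $C$ are dense. They satisfy $\langle\xi,e^{-tH(p)}\xi\rangle\le C^2Z_{t+2}(p)$. It follows that $E(p)=-\lim_{t\to\infty} t^{-1}\log Z_t(p)$.

By the same expansion and Wick's theorem,
$$Z_t(p)=\sum_m\frac1{m!}\int\prod_{i=1}^m\Big(ds_i\,ds_i'\,dk_i\,v(k_i)^2e^{-\tau_i|k_i|}\Big)\exp\Big(-\frac12\int_0^t\Big|p-\sum_ik_i1_{[s_i,s_i']}(s)\Big|^2ds\Big),$$
where $0<s_i<s_i'<t$ and $\tau_i=s_i'-s_i$. For each $i$ insert
$$e^{-\tau|k|}=\int_0^\infty\frac{\tau}{\sqrt{2\pi a^3}}\,e^{-\tau^2/2a}\,e^{-a|k|^2/2}\,da .\tag{4.1}$$
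The dependence on $(p,k)$ is then $\prod_iv(k_i)^2\,e^{-\mathcal Q/2}$, with the quadratic form
$$\mathcal Q(p,k)=\int_0^t\Big|p-\sum_ik_i1_{[s_i,s_i']}\Big|^2ds+\sum_ia_i|k_i|^2 .$$
Apply the Cauchy–Schwarz inequality to $tp=\int_0^t(p-\sum_ik_i1_{[s_i,s_i']})ds+\sum_i\tau_ik_i$. This gives
$$\mathcal Q\ge A|p|^2,\qquad A=\frac{t^2}{t+\sum_i\tau_i^2/a_i}.$$
Thus $\mathcal Q-A|p|^2$ is a nonnegative quadratic form, and so it is convex.

The function $v^2$ is a positive superposition of indicator functions of centred balls. By Prékopa's theorem [14], marginals of log-concave functions are log-concave. Therefore
$$p\mapsto e^{A|p|^2/2}\int\prod_i1_{|k_i|<R_i}\,e^{-\mathcal Q/2}\,dk$$
is log-concave. It is also radial, hence nonincreasing in $|p|$.

Let $\mathbb E$ denote expectation for the probability measure obtained by normalizing the expansion of $Z_t(p')$. Using Jensen's inequality twice, we get
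$$\frac{Z_t(p)}{Z_t(p')}\ge\mathbb E\,e^{A(|p'|^2-|p|^2)/2}\ge\exp\frac{t^2(|p'|^2-|p|^2)}{2\big(t+\mathbb E\sum_i\tau_i^2/a_i\big)} .\tag{4.2}$$

Divide (4.1) by $\tau$ and differentiate in $\tau$. This shows that the conditional mean of $\tau_i^2/a_i$ is $1+\tau_i|k_i|$. Put $\Sigma=\sum_i(1+\tau_i|k_i|)$. Then $Z_t(p')\,\mathbb Ee^{\Sigma/2}$ is the function $Z_t(p')$ for the model with dispersion $\omega/2$ and form factor $e^{1/4}v$. That Hamiltonian is bounded below by $-2\sqrt e\,\|\omega^{-1/2}v\|^2$. Also $Z_t(p')\ge e^{-t|p'|^2/2}$, by Jensen's inequality. Hence
$$\mathbb E\Sigma\le2\log\mathbb Ee^{\Sigma/2}\le t\big(|p'|^2+7\|\omega^{-1/2}v\|^2\big).$$
Insert this in (4.2), take logarithms, divide by $t$, and let $t\to\infty$. ∎

Write $E(p)=e(|p|)$. Since $r^2/2-e(|r|)$ is convex and even, $e'(r)\le r$. Together with Lemma 4 this gives $R_*\ge1$. Moreover, on bounded sets, wherever the gradient exists and $p\neq 0$,
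$$\nabla E(p)=e'(|p|)\,p/|p|,\qquad e'(|p|)\ge c|p| .\tag{4.3}$$

## 5. Ground states at arbitrary coupling

Fix closed centred balls $K\subsetneq K'\subset S$. Constants may depend on $v$, $K$ and $K'$.

### 5.1 A priori bounds

Since $v\ge v^\sigma\ge0$, we have $\langle|\xi|,H(p)|\xi|\rangle\le\langle\xi,H_\sigma(p)\xi\rangle$. Hence $E_\sigma\ge E$ everywhere. Testing with vectors whose photon momenta stay away from $0$ gives $E_\sigma\to E$ pointwise. By convexity the convergence is locally uniform.

**Lemma 5.** *There is $\beta<1$ such that the following hold for $p\in K'$ and small $\sigma$. Put $\varepsilon=(1-\beta)/4$ and $T=H_\sigma(p)-E_\sigma(p)$.*

*(a) $E_\sigma(q)\ge E_\sigma(p)-\beta|p-q|$ for all $q$. Moreover, $H_\sigma(p)\ge E_\sigma(p)$ on all of $\mathcal F$.*

*(b) The spectrum of $T$ on $\mathcal F_\sigma$ in $[0,\varepsilon\sigma]$ is discrete. Call a normalized eigenvector $\psi$ with eigenvalue $\tau\in[0,\varepsilon\sigma]$ a* low eigenvector. *It satisfies*
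$$\|a(k_1)\cdots a(k_m)\psi\|\le\prod_i\frac{v^\sigma(k_i)}{\varepsilon|k_i|},\qquad\|(\mathcal N+1)^{m/2}\psi\|\le C_m|\log\sigma|^{m/2}.\tag{5.1}$$

*(c) For a low eigenvector, $k\mapsto a(k)\psi$ is a symbol of order $-3/2$, uniformly in $p$ and $\sigma$. It vanishes for $|k|<\sigma$.*

*(d) $0\le E_\sigma(p)-E(p)\le C\sigma$.*

*Proof.* (a) By Lemma 4 and the definition of $S$, there is $\beta_0<1$ with $E(p)-E(q)\le\beta_0|p-q|$ for $p\in K'$ and all $q$. Put $l=(1-\beta_0)/2$, and take $\sigma$ so small that $E_\sigma-E\le l^2/2$ on $K'$. For $|p-q|\ge l$ the claimed inequality then holds with constant $\beta_0+l/2$.

For a unit vector $\hat q$, the function $s\mapsto E_\sigma(p)-E_\sigma(p+s\hat q)+s^2/2$ is convex and vanishes at $0$. So its ratio to $s$ is nondecreasing. Comparing with $s=l$ gives the inequality for $|p-q|<l$, with $\beta=\beta_0+l$.

On $\mathcal F_\sigma^\perp$ the operator $H_\sigma(p)$ is a direct integral of the operators $H_\sigma(p-\sum k_i)|_{\mathcal F_\sigma}+\sum|k_i|$, with $|k_i|<\sigma$. This gives the second claim.

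(b) We use the HVZ theorem for the massive Nelson model ([8]; [10, Theorem 1.2]). For a smooth massive dispersion $\tilde\omega$, with fiber ground state energy $\tilde E$, it states that the essential spectrum at momentum $p$ begins at
$$\inf_{m\ge1}\ \inf_{k_1,\dots,k_m}\Big[\tilde E\big(p-\textstyle\sum k_i\big)+\sum\tilde\omega(k_i)\Big].$$
Choose a smooth, radially nondecreasing $\tilde\omega\ge\max(|k|,\sigma/2)$ equal to $|k|$ for $|k|\ge\sigma$. The massive operator with form factor $v^\sigma$ agrees with $H_\sigma(p)$ on $\mathcal F_\sigma$. By (a) and the direct integral decomposition, the threshold above is at least $E_\sigma(p)+2\varepsilon\sigma$.

For $|k_i|\geq\sigma$ the pull-through formula reads
$$\Big(H_\sigma\big(p-\textstyle\sum k_i\big)+\sum|k_i|-E_\sigma(p)-\tau\Big)\prod_ia(k_i)\,\psi=\sum_jv^\sigma(k_j)\prod_{i\ne j}a(k_i)\,\psi .$$
By (a), the operator in brackets is at least $3\varepsilon\sum|k_i|$. Induction on $m$ gives the first bound in (5.1). Squaring and integrating bounds the factorial moments of $\mathcal N$, which gives the second.

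(c) For $m=1$ the formula says
$$a(k)\psi=v^\sigma(k)B_k^{-1}\psi,\qquad B_k=H_\sigma(p-k)+|k|-E_\sigma(p)-\tau\ge3\varepsilon|k| .\tag{5.2}$$
We have $\nabla_kB_k=k/|k|-(p-k-P_f)$ and $(p-k-P_f)^2\le C(B_k+1)$. So $\|(\nabla_kB_k)B_k^{-1}\|\le C/|k|$ for $\sigma\le|k|\le\kappa$. The higher derivatives $\partial^\alpha B_k$ are scalars of size $O(|k|^{1-|\alpha|})$. Hence $\|\partial^\alpha B_k^{-1}\|\le C_\alpha|k|^{-1-|\alpha|}$.

(d) For $\sigma'<\sigma$, use a ground state of $H_{\sigma'}(p)$ as a trial vector for $H_\sigma(p)$ on $\mathcal F$. By (5.1),
$$E_\sigma(p)\le E_{\sigma'}(p)+C\int_{|k|\le2\sigma}v^2/|k|\,dk\le E_{\sigma'}(p)+C\sigma .$$
Let $\sigma'\to0$. ∎

We also need a sharper bound on $B_k$. The identity $H_\sigma(p-k)=\frac12H_\sigma(p)+\frac12H_\sigma(p-2k)-\frac12k^2$ and part (a) give
$$B_k\ge\tfrac12T+\varepsilon|k|\qquad(\sigma\le|k|\le4\varepsilon).\tag{5.3}$$

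### 5.2 Good momenta

Put
$$\sigma_n=n2^{-n},\qquad M_n=n^4,\qquad\ell_n=(\sigma_n/M_n)^{1/2}.$$
Let $\mathcal G_n$ be the set of $p\in K$ at which $E$ is differentiable and
$$|E(p+q)-E(p)-q\cdot\nabla E(p)|\le M_n|q|^2\quad\text{for all }q .$$
These sets increase with $n$.

**Lemma 6.** $|K\setminus\mathcal G_n|\le Cn^{-4}$.

*Proof.* Let $\mu\ge0$ be the distributional Laplacian of the convex function $p^2/2-E(p)$. Suppose that $E$ is differentiable at $p\in K$ and that $\mu(B(p,s))\le Ls^3$ for all $s\le2$. The function
$$R(q)=\tfrac12q^2-\big(E(p+q)-E(p)-q\cdot\nabla E(p)\big)$$
is convex and nonnegative. Its mean over the sphere $|q|=r\le2$ is $\int_0^r\mu(B(p,s))(4\pi s^2)^{-1}ds\le Lr^2$.

For $|q|\le1$, the value $R(q)$ is at most the mean of $R$ over $B(q,|q|)$. This is at most $8$ times the mean over $B(0,2|q|)$. So $R(q)\le32L|q|^2$. For $|q|\ge1$ we have $R(q)\le q^2/2+2|q|\le 3q^2$.

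Hence $p\in\mathcal G_n$ if $L=M_n/64$ and $n$ is large. By the Hardy–Littlewood maximal inequality, the hypothesis on $\mu$ fails only on a subset of $K$ of measure at most $C/L$. ∎

Call $(p,u)$ *$n$-admissible* if $|p-p_0|\le\ell_n$ and $u=\nabla E(p_0)$ for some $p_0\in\mathcal G_n$. Until the end of Section 5.4, $n$ is large, $(p,u)$ is $n$-admissible, $M=M_n$, and $\sigma\in[\sigma_{n+1},\sigma_n]$. Then $p\in K'$, $|u|\le\beta$ and $\sigma_n\le2\sigma$.

Put $V=p-P_f-u$. Admissibility gives $E(p+q)\ge E(p)+u\cdot q-2Mq^2-3\sigma_n$. On the other hand,
$$H_\sigma(p)+q\cdot(V+u)+\tfrac12q^2=H_\sigma(p+q)\ge E(p+q).$$
With Lemma 5(d) this yields $-q\cdot V\le T+3Mq^2+C\sigma$ for every $q$. Take $|q|=\sqrt{s/M}$ with $s\ge\sigma$. We obtain $\pm V_i\le C\sqrt{M/s}\,(T+s)$ for each component $V_i$. Therefore every low eigenvector satisfies
$$\|(T+s)^{-1/2}V\psi\|\le C\sqrt M\qquad(s\ge\sigma).\tag{5.4}$$

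Since $B_k\psi=(\omega-k\cdot u-k\cdot V+k^2/2)\psi$, formula (5.2) gives
$$\big(a(k)-f^\sigma_u(k)\big)\psi=f_u^\sigma(k)\,B_k^{-1}\big(k\cdot V-\tfrac12k^2\big)\psi .$$
By (5.3) and (5.4), the right side has norm at most $Cf_u^\sigma(k)\sqrt{M|k|}$ for $|k|\le4\varepsilon$. So for $r\le4\varepsilon$,
$$\int_{|k|\le r}\|(a(k)-f_u^\sigma(k))\psi\|^2dk\le CMr .$$

Split a photon configuration as $(X,Z)$, where $X$ contains the momenta with $|k|>r$ and $Z$ the others. Let $\Omega_r=W(1_{|k|\le r}f_u^\sigma)\Omega$, a nonnegative function of $Z$. Conjugate the inequality $1-|\Omega\rangle\langle\Omega|\le\mathcal N$ by this Weyl operator. For any unit vector $\xi$ in the span of at most two orthonormal low eigenvectors, we get
$$\|\xi-\zeta\otimes\Omega_r\|\le C\sqrt{Mr},\qquad\zeta(X)=\int\Omega_r(Z)\,\xi(X,Z)\,dZ .\tag{5.5}$$

### 5.3 The gap

**Proposition 7.** *For large $n$, the spectrum of $T$ in $[0,\varepsilon\sigma]$ consists only of the simple eigenvalue $0$.*

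*Proof.* Otherwise there are two real orthonormal low eigenvectors. Let $\xi_\pm$ denote the positive and negative parts of a real function $\xi$. The function $\|\xi_+\|-\|\xi_-\|$ is continuous and odd on the unit circle of their real span. So this span contains a unit vector $\xi$ with $\|\xi_\pm\|^2=1/2$.

Put $A=\frac12(p-P_f)^2+H_f+\mu$. Choose the constant $\mu$, independent of $p$ and $\sigma$, so large that $\|A^{-1/2}\Phi(v^\sigma)A^{-1/2}\|\le1/2$ and $\nu:=\mu+E_\sigma(p)\ge1$. Then
$$\mathcal R:=(T+\nu)^{-1}=\sum_{l\ge0}A^{-1}\big(\Phi(v^\sigma)A^{-1}\big)^l .\tag{5.6}$$
We derive incompatible bounds on $\langle\xi_+,\mathcal R\xi_-\rangle$.

*Upper bound.* Since $A$ acts by multiplication, $\xi_\pm\in D(T)$ and $\langle\xi_+,T\xi_-\rangle=-\langle\xi_+,\Phi(v^\sigma)\xi_-\rangle\le0$. Hence
$$\langle\xi_+,T\xi_+\rangle+\langle\xi_-,T\xi_-\rangle\le\langle\xi,T\xi\rangle\le\varepsilon\sigma .$$
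Now use $\mathcal R=\nu^{-1}(1-T\mathcal R)$ and $\xi_+\perp\xi_-$. This gives
$$\langle\xi_+,\mathcal R\xi_-\rangle\le\|T^{1/2}\xi_+\|\,\|T^{1/2}\xi_-\|\le\varepsilon\sigma .\tag{5.7}$$

*Lower bound.* Let $\delta=1/100$. Choose $r=c/M$, with $c$ so small that the error in (5.5) is at most $\delta$. Taking positive or negative parts is a contraction in $L^2$, and $\Omega_r\ge0$. So
$$\|\xi_\pm-\zeta_\pm\otimes\Omega_r\|\le\delta .$$
By (5.1), the mean of $|X|$ in the state $\xi$ is at most $C\log M$. By Markov's inequality there is an integer $1\le L\le C\log M$ with $\|1_{|X|>L}\,\zeta\|\le\delta$. Thus $\|1_{|X|\le L}\,\zeta_\pm\|$ is within $2\delta$ of $2^{-1/2}$. It follows that the nonnegative functions
$$\gamma_\pm(Z)=\int_{|X|\le L}\zeta_\pm(X)\,\xi_\pm(X,Z)\,dX$$
satisfy $\|\gamma_\pm-\frac12\Omega_r\|\le5\delta$.

Let $\mathcal Z=\{Z:\sum_{k\in Z}|k|\le1\}$. Since $\langle\Omega_r,H_f\Omega_r\rangle\le Cr$, Markov's inequality gives, for large $n$,
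$$\int_{\mathcal Z}\gamma_+\gamma_-\,dZ\ge\tfrac14(1-Cr)-5\delta-25\delta^2\ge\tfrac18 .\tag{5.8}$$

Put $w=1_{|k|>r}v^\sigma$ and $w^X=\prod_{k\in X}w(k)$. By (5.1), $|\zeta(X)|\le\sqrt2\,(\varepsilon r)^{-L}w^X$ for $|X|\le L$. Therefore
$$\sum_{m\le L}\big(a(w)^m\xi_\pm\big)(\emptyset,Z)\ge\int_{|X|\le L}w^X\xi_\pm(X,Z)\,dX\ge2^{-1/2}(\varepsilon r)^L\gamma_\pm(Z).\tag{5.9}$$

In (5.6) write $\Phi(v^\sigma)=a^*(w)+a(w)+\Phi(v^\sigma-w)$ and expand. All resulting terms preserve positivity. We therefore get a lower bound by keeping only
$$A^{-1}\big(a^*(w)A^{-1}\big)^m\;1_{\{X=\emptyset,\ Z\in\mathcal Z\}}\;\big(a(w)A^{-1}\big)^{m'},\qquad0\le m,m'\le L .$$
Every configuration contributing to these terms has field energy at most $1+\kappa L$. So $A\le CL^2$ on all of them. By (5.8) and (5.9),
$$\langle\xi_+,\mathcal R\xi_-\rangle\ge\tfrac1{16}(CL^2)^{-2L-1}(\varepsilon r)^{2L}\ge e^{-C'(\log n)^2}.$$
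Since $\sigma\le n2^{-n}$, this contradicts (5.7) for large $n$. ∎

### 5.4 Removing the cutoff

If $\psi$ is a ground state, so is $|\psi|$. We may thus choose the normalized ground state $\psi_\sigma(p)$ nonnegative.

Its vacuum component is positive. Indeed, suppose its first nonzero component has $m\ge1$ photons. The eigenvalue equation then gives $\int v^\sigma(k)\psi_\sigma(X\cup\{k\})dk=0$ for $|X|=m-1$. By (5.1), $\psi_\sigma$ is supported on configurations on which $v^\sigma>0$. So the $m$-photon component vanishes, a contradiction.

By analytic perturbation theory, $E_\sigma$ and $\psi_\sigma$ are smooth near $p$.

**Proposition 8.** *For large $n$, $\sigma\in[\sigma_{n+1},\sigma_n]$ and $n$-admissible $(p,u)$,*
$$\|\nabla\psi_\sigma(p)\|\le C/\ell_n,\qquad|\nabla E_\sigma(p)-u|\le C\sqrt{M\sigma}.\tag{5.10}$$
*If $p\in\mathcal G_n$ and $u=\nabla E(p)$, then the limit $\phi(p)$ exists, and*
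$$\|W(-f_u^\sigma)\psi_\sigma(p)-\phi(p)\|\le C(M\sigma)^{1/4},\tag{5.11}$$
$$|E_\sigma(p)+\Lambda^\sigma(u)-E(p)-\Lambda(u)|\le C\sqrt M\,\sigma^{3/2}.\tag{5.12}$$

*Proof.* Write $\psi=\psi_\sigma(p)$. Perturbation theory gives $\nabla E_\sigma-u=\langle\psi,V\psi\rangle$ and $\nabla\psi=-T^{-1}(1-|\psi\rangle\langle\psi|)V\psi$. So (5.10) follows from (5.4) with $s=\sigma$ and from Proposition 7.

Next let $\sigma'\in[\sigma_{n+1},\sigma_n]$. Put $d=f_u^{\sigma'}-f_u^\sigma$, which is real and supported in $|k|\le2\sigma_n$. Completing the square gives, on $\mathcal F$,
$$H_\sigma(p)+\Lambda^\sigma(u)=\tfrac12V^2+u\cdot p-\tfrac12u^2+W(f_u^\sigma)\,d\Gamma(\omega-k\cdot u)\,W(f_u^\sigma)^* .$$
Also $W(d)^*VW(d)=V-U$, where $U=\Phi(kd)+\langle d,kd\rangle$. Hence $\xi=W(d)\psi$ satisfies
$$\langle\xi,H_{\sigma'}(p)\xi\rangle+\Lambda^{\sigma'}(u)=E_\sigma(p)+\Lambda^\sigma(u)-\operatorname{Re}\langle V\psi,U\psi\rangle+\tfrac12\|U\psi\|^2 .\tag{5.13}$$

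By (5.1), $\|U\psi\|\le C\sigma$. By (5.2)–(5.4), $|\langle V\psi,a(k)\psi\rangle|\le C\sqrt M/|k|$ for $|k|\le2\sigma_n$. For the creation part of $U$ we use $a(k)V=(V-k)a(k)$, and for its scalar part we use (5.10). This gives
$$|\langle V\psi,U\psi\rangle|\le C\int_{|k|\le2\sigma_n}|k|^{-1/2}\Big(\frac{\sqrt M}{|k|}+|k|^{-1/2}\Big)dk+C\sigma\sqrt{M\sigma}\le C\sqrt M\sigma^{3/2}.$$

Now use $H_{\sigma'}(p)\ge E_{\sigma'}(p)$ on $\mathcal F$ in (5.13), and then exchange the roles of $\sigma$ and $\sigma'$. We obtain
$$|E_\sigma(p)+\Lambda^\sigma(u)-E_{\sigma'}(p)-\Lambda^{\sigma'}(u)|\le C\sqrt M\sigma^{3/2}.\tag{5.14}$$
Inserting this back in (5.13) gives $\langle\xi,(H_{\sigma'}(p)-E_{\sigma'}(p))\xi\rangle\le C\sqrt M\sigma^{3/2}$.

Suppose $\sigma'\le\sigma$. Then $\xi$ is a real unit vector in $\mathcal F_{\sigma'}$. By Proposition 7 it is within $C(M\sigma)^{1/4}$ of $\pm\psi_{\sigma'}(p)$. To find the sign, apply (5.5) to $\psi$ with $r=2\sigma$. It shows that $\xi$ is within $C\sqrt{M\sigma}$ of the nonnegative vector $\zeta\otimes W(1_{|k|\le2\sigma}f_u^{\sigma'})\Omega$. So the sign is $+$, and
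$$\|W(-f_u^\sigma)\psi_\sigma(p)-W(-f_u^{\sigma'})\psi_{\sigma'}(p)\|\le C(M\sigma)^{1/4}.\tag{5.15}$$

If $p\in\mathcal G_n$, then $(p,\nabla E(p))$ is $m$-admissible for every $m\ge n$. Summing (5.14) and (5.15) over these scales gives the existence of $\phi(p)$ and the bounds (5.11) and (5.12). ∎

Since $K$ is arbitrary, Lemma 6 and Proposition 8 prove Theorem 1(b).

### 5.5 Electrons are subluminal at all momenta

Let $\alpha=0$ and suppose $R_*<\infty$. For almost every $p\in S$ the ground states $\psi=\psi_\sigma(p)$ exist for small $\sigma$, and $\nabla E_\sigma(p)\to u=\nabla E(p)$. By (5.2) and Jensen's inequality,
$$\|a(k)\psi\|\ge v^\sigma(k)\langle\psi,B_k^{-1}\psi\rangle\ge\frac{v^\sigma(k)}{\langle\psi,B_k\psi\rangle}=\frac{v^\sigma(k)}{|k|-k\cdot\nabla E_\sigma(p)+k^2/2}.$$
On the other hand, $H_\sigma(p)\ge\frac12H_f-2\|\omega^{-1/2}v\|^2$ and $E_\sigma(p)\le p^2/2$. So $\langle\psi,H_f\psi\rangle\le R_*^2+4\|\omega^{-1/2}v\|^2$.

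Let $\chi=1$ on $|k|\le r_0$. Fatou's lemma gives
$$R_*^2+4\|\omega^{-1/2}v\|^2\ge\int_{|k|\le r_0}\frac{|k|\,v^2\,dk}{(|k|-k\cdot u+k^2/2)^2}=2\pi\lambda^2\int_0^{r_0}\frac{dr}{(1+r/2)^2-|u|^2}.$$
The right side tends to infinity as $|u|\uparrow1$. Hence $e'\le\beta_*$ almost everywhere on $(0,R_*)$, for some $\beta_*<1$.

Since $e'(r)-r$ is nonincreasing, $e'(r)\le\beta_*+r-R_*$ for almost every $r>R_*$. This contradicts the definition of $R_*$. Theorem 1 is proved. ∎

## 6. Convergence of the approximating vectors

In this section $g\in C_c^\infty(\mathbb R^3\setminus\{0\})$ and $h\in C_c^\infty(\mathbf S)$. We assume that on $\operatorname{supp}h$ every $p_j$ is nonzero, and that the directions $p_j/|p_j|$ lie in fixed, pairwise disjoint, closed spherical caps. Such functions $h$ span a dense subspace of $L^2(\mathbf S)$.

By (4.3), the velocities $\nabla E_j(p_j)$ lie in pairwise disjoint compact subsets $\mathcal K_j$ of the open unit ball. Fix $\delta>0$ so that the closed $4\delta$-neighbourhoods of the $\mathcal K_j$ are still disjoint and inside that ball. Choose closed centred balls $K_j\subset S_j$ whose product contains $\operatorname{supp}h$, and put $\mathbf G_n=\prod_j\mathcal G_{j,n}$. By Lemma 6,
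$$\|(1-1_{\mathbf G_n})h\|\le Cn^{-2}.\tag{6.1}$$

Throughout the section, $n$ is large and
$$t\in[2^n,2^{n+1}],\qquad\sigma=\sigma_n,\quad M=M_n,\quad\ell=\ell_n,\quad\rho=n^{-5}.$$
Thus $n\le\sigma t\le2n$, while $M\sigma$ and $(t\ell)^{-1}$ are exponentially small in $n$. A quantity is *negligible*, written $O(n^{-\infty})$, if it is $O(n^{-m})$ for every $m$, uniformly in $t$ and in the cell $c$ introduced next.

### 6.1 Velocity cells

Take a smooth nonnegative partition of unity $\{\pi_\nu\}$ on $\mathbb R^{3N}$. We require that the supports have diameter at most $\ell/2$ and bounded overlap, and that $|\nabla\pi_\nu|\le C/\ell$. Keep those $\nu$ for which $\operatorname{supp}\pi_\nu$ contains a point $p_\nu\in\mathbf G_n\cap\operatorname{supp}h$, and put $u_\nu=\nabla\mathcal E(p_\nu)$.

Partition velocity space into a grid of cubes $c$ of diameter $\rho$. For each cube containing some $u_\nu$, let $u_c$ be one such point, and set
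$$h_c=h\sum_{\nu:\,u_\nu\in c}\pi_\nu .$$
There are at most $Cn^{15N}$ such cells, so a sum of negligible terms over the cells is negligible. We have
$$\sum_c|h_c|\le|h|,\qquad\sum_ch_c=h\ \text{ on }\mathbf G_n,\qquad|\nabla h_c|\le C/\ell .$$

Put $\mathcal E_\sigma(p)=\sum_jE_{j,\sigma}(p_j)$. By (5.10),
$$|\nabla\mathcal E_\sigma(p)-u_\nu|\le C\sqrt{M\sigma}\qquad\text{for }|p-p_\nu|\le\ell .\tag{6.2}$$
Hence $|\nabla\mathcal E_\sigma-u_c|\le2\rho$ on $\operatorname{supp}h_c$. Using (5.10) again, $|\nabla\mathcal E-u_c|\le3\rho$ on $\mathbf G_n\cap\operatorname{supp}h_c$.

Define
$$X_c(t)=\mathcal U\Big[h_c\,e^{-it\mathcal E_\sigma}\bigotimes_j\psi_{j,\sigma}(p_j)\Big].$$
Let $\iota_j:\mathfrak h\to\mathfrak h^N$ be the $j$-th inclusion, and put $w_j=v_j^\sigma e^{-ik\cdot x_j}$. Then $X_c$ solves exactly
$$i\partial_tX_c=\Big(-\tfrac12\Delta_x+d\Gamma(\omega)-\sum_j\Phi(\iota_jw_j)\Big)X_c .\tag{6.3}$$
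Under $\mathcal U$, the operator $-i\nabla_{x_j}$ corresponds to $p_j-P_f^{(j)}$. All photon momenta in $X_c$ are at most $\kappa$. So (5.1) gives
$$\|(\mathcal N+1)^{m/2}X_c\|\le C_mn^{m/2}\|h_c\|,\qquad\|X_c\|_{H^2_x}\le Cn^2 .\tag{6.4}$$

Let $a_j(k)$ be the annihilation operators of the $j$-th field. By Lemma 5(c), $a_j(k)X_c=e^{-ik\cdot x_j}s_j(k)$. Here $s_j$ is a symbol of order $-3/2$ with values in $L^2(\mathbb R^{3N};\mathcal F^{\otimes N})$, and it vanishes for $|k|<\sigma$. Let $\Pi_j$ be the projection onto $|y-x_j|>\delta t$, acting in the variable $k$. Then (3.5) gives
$$\|\Pi_j\,a_j(\cdot)X_c\|+t\|\Pi_j\,\omega\,a_j(\cdot)X_c\|+t\|\Pi_j\,k\,a_j(\cdot)X_c\|=O(n^{-\infty}),\tag{6.5}$$
$$t\|\Pi_jw_j\|+\|\Pi_j\,f^\sigma_{j,u_c}e^{-ik\cdot x_j}\|=O(n^{-\infty}).\tag{6.6}$$

**Lemma 9.** $\|1_{|x/t-u_c|\ge3\rho}\,X_c(t)\|=O(n^{-\infty})$.

*Proof.* Write $X_c=\mathcal U[e^{-it\mathcal E_\sigma}\Xi]$. By (5.10), $\|\nabla\Xi\|_{L^2}\le C/\ell$. Multiplication by $e^{iq\cdot x/t}$ replaces $p$ by $p-q/t$ under $\mathcal U$. This changes $\Xi$ by at most $C|q|/(t\ell)$ in norm.

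If $|q|\le t\ell/2$ and $p\in\operatorname{supp}h_c$, then (6.2) gives
$$|t\mathcal E_\sigma(p-q/t)-t\mathcal E_\sigma(p)+q\cdot\nabla\mathcal E_\sigma(p)|\le C|q|\sqrt{M\sigma}.$$
Therefore
$$\big\|e^{iq\cdot x/t}X_c-\mathcal U[e^{iq\cdot\nabla\mathcal E_\sigma}e^{-it\mathcal E_\sigma}\Xi]\big\|\le C|q|\big((t\ell)^{-1}+\sqrt{M\sigma}\big).$$
For $|q|>t\ell/2$ this bound is trivial.

Let $\varphi$ be a rescaled bump function equal to $1$ on $B(u_c,2\rho)$ and supported in $B(u_c,3\rho)$. Integrate the last bound against $\hat\varphi(q)$, using $\int|q||\hat\varphi|\,dq\le C/\rho$. Since $\varphi(\nabla\mathcal E_\sigma)\Xi=\Xi$, we get $\varphi(x/t)X_c=X_c+O(n^{-\infty})$. ∎

Let $\vartheta_c$ be a rescaled bump function of $x/t$ with values in $[0,1]$, equal to $1$ for $|x/t-u_c|\le3\rho$ and supported in $|x/t-u_c|\le4\rho$. These supports have bounded overlap. So for any vectors $\xi_c$,
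$$\Big\|\sum_c\vartheta_c\xi_c\Big\|^2\le C\sum_c\|\vartheta_c\xi_c\|^2 .\tag{6.7}$$

### 6.2 Photons above the cutoff

Choose smooth functions $0\le\gamma_j\le1$ on $\mathbb R^3$, equal to $1$ on the $2\delta$-neighbourhood of $\mathcal K_j$ and supported in its $3\delta$-neighbourhood. Their supports are disjoint, so
$$J_t(g_1,\dots,g_N)=\sum_j\gamma_j(y/t)\,g_j$$
is a contraction. For $x\in\operatorname{supp}\vartheta_c$ we have
$$|y-x_j|\le\delta t\ \Longrightarrow\ \gamma_j(y/t)=1\ \text{ and }\ y\in A_j(x).\tag{6.8}$$
Let $H^\sigma$ be $H$ with each $v_j$ replaced by $v_j^\sigma$.

**Lemma 10.** $\|(H^\sigma-i\partial_t)\,\Gamma(J_t)\,\vartheta_cX_c\|=t^{-1}O(n^{-\infty})$.

*Proof.* Put $J=J_t$ and $\mathsf B=\omega J-J\omega-i\dot J$. Let $d\Gamma(J,\mathsf B)$ act on $m$-photon vectors as $\sum_{i=1}^m J\otimes\dots\otimes\mathsf B\otimes\dots\otimes J$, with $\mathsf B$ in the $i$-th place. By (6.3) and (3.3), the vector to be estimated equals
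$$\Gamma(J)\big[-\tfrac12\Delta_x-i\partial_t,\vartheta_c\big]X_c-\sum_j\Big(a^*(w_j-J\iota_jw_j)\Gamma(J)+\Gamma(J)a(J^*w_j-\iota_jw_j)\Big)\vartheta_cX_c+d\Gamma(J,\mathsf B)\vartheta_cX_c .$$

*First term.* The commutator applied to $X_c$ is $t^{-1}$ times a finite sum of terms $\varphi X_c$ and $\varphi\,\partial X_c$, with constant coefficients. Here $\partial$ is an $x$-derivative, $\varphi$ is real and supported in $|x/t-u_c|\ge3\rho$, and $\varphi$ and $\partial\varphi$ are bounded by a power of $n$. The terms $\varphi X_c$ are negligible by Lemma 9. So are the others, by Lemma 9, (6.4) and
$$\|\varphi\,\partial X_c\|^2=-\langle\varphi^2X_c,\partial^2X_c\rangle-2\langle\varphi(\partial\varphi)X_c,\partial X_c\rangle .$$

*Second term.* By (6.8), the arguments of $a^*$ and $a$ have norm at most $2\|\Pi_jw_j\|$ on $\operatorname{supp}\vartheta_c$. Now use (6.6) and (6.4).

*Third term.* The components of $\mathsf B$ are $\mathsf B_j=[\omega,\gamma_j(y/t)]-i\partial_t\gamma_j(y/t)$. Since $\omega$ is Lipschitz, the Fourier representation of $\gamma_j$ gives $\|\mathsf B_j\|\le C/t$. For $\xi=\vartheta_cX_c$ we have
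$$\|d\Gamma(J,\mathsf B)\xi\|^2\le\langle\xi,\mathcal N\,d\Gamma(\mathsf B^*\mathsf B)\xi\rangle\le\|\mathsf B\|\,\|\mathcal N^{3/2}\xi\|\sum_j\|\mathsf B_j\,a_j(\cdot)\xi\| .\tag{6.9}$$
Write $[\omega,\gamma_j]=(1-\gamma_j)\omega-\omega(1-\gamma_j)$, and use $\|\omega s\|=\|\nabla_ys\|$ on the second summand. By (6.8), for $x\in\operatorname{supp}\vartheta_c$,
$$\|\mathsf B_js\|\le\|\Pi_j\,\omega s\|+\|\Pi_j\,ks\|+Ct^{-1}\|\Pi_js\| .$$
So $\|\mathsf B_ja_j(\cdot)\xi\|=t^{-1}O(n^{-\infty})$ by (6.5). The right side of (6.9) is therefore $t^{-2}O(n^{-\infty})$. ∎

### 6.3 Photons below the cutoff

For a cell $c$ write $u=u_c$, and put
$$b_c[z]=\sum_jf^\sigma_{j,u}\,e^{-ik\cdot z_j},\qquad\Lambda_c=\sum_j\big(\Lambda_j(u_j)-\Lambda_j^\sigma(u_j)\big),$$
$$\mathcal C_{c,t}(w)=e^{it\Lambda_c}\,D_t(w)\,W(g_t)\,W(-b_c[tw]).$$
Our approximate solution on $[2^n,2^{n+1}]$ is
$$\Psi^{(n)}_t=\sum_c\mathcal C_{c,t}(u_c)\,\Gamma(J_t)\,\vartheta_cX_c(t).$$
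It lies in $D(H)$ and is continuously differentiable in $t$. This follows from (6.4), because $J_t$ preserves $D(\omega)$ and the arguments of the Weyl operators are $C^1$ in $\mathfrak h$ with bounded support.

**Proposition 11.** $\|(H-i\partial_t)\Psi_t^{(n)}\|\le Ct^{-1}n^{-2}$.

*Proof.* If $i\dot G=\omega G-s$, then
$$W(G)^*(H_f-i\partial_t)W(G)=H_f-i\partial_t+\Phi(s)+\operatorname{Re}\langle s,G\rangle .$$
Also $W(G)^*\Phi(f)W(G)=\Phi(f)+2\operatorname{Re}\langle f,G\rangle$. Apply these identities successively to $F_t(u)$, $g_t$ and $-b_c[tu]$, whose sources $s$ are $v[tu]$, $0$ and $-\eta_\sigma v[tu]$. With the definitions of $\theta_t$ and $\Lambda_c$, we find
$$\mathcal C_{c,t}(u)^*(H-i\partial_t)\,\mathcal C_{c,t}(u)=H^\sigma-i\partial_t+R_1+R_2+R_3,$$
where
$$R_1=-\Phi\big((1-\eta_\sigma)(v[x]-v[tu])\big),\qquad R_2=-2\operatorname{Re}\langle v[x]-v[tu],G_c\rangle,$$
$$R_3=\sum_{i\ne j}\int v_i^\sigma f_{j,u}^\sigma\cos\big(tk\cdot(u_i-u_j)\big)dk,$$
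and
$$G_c=F_t(u)+g_t-b_c[tu]=(1-\eta_\sigma)\sum_jf_{j,u}e^{-itk\cdot u_j}+(g-\mathbf f_u)e^{-it\omega}.\tag{6.10}$$

On $\operatorname{supp}\vartheta_c$ we have $|x-tu|\le4\rho t$. So the argument of $\Phi$ in $R_1$ has norm at most
$$C\rho t\Big(\int_{|k|\le2\sigma}|k|\,dk\Big)^{1/2}\le C\sigma^2\rho t .$$

For $R_2$, consider $\nabla_z\langle v[z],G_c\rangle$ with $|z-tu|\le4\rho t$. The first term on the right of (6.10) contributes at most $C\int_{|k|\le2\sigma}|k|^{-1}dk\le C\sigma^2$. The second contributes $O(t^{-2})$, by (3.4) with $\mu=2$ and the phases $k\cdot z_j/t-\omega$. Hence $|R_2|\le C\sigma^2\rho t$.

By Lemma 3(a), $R_3=t^{-1}O(n^{-\infty})$.

Since $\sigma^2\rho t\le4n^{-3}/t$, these bounds and (6.4) give
$$\|(R_1+R_2+R_3)\Gamma(J_t)\vartheta_cX_c\|\le Ct^{-1}n^{-5/2}\|h_c\| .$$
All operators in this expression, and also $\mathcal C_{c,t}(u)$, commute with $\vartheta_c$. So we can sum over $c$ using (6.7) and $\sum_c\|h_c\|^2\le\|h\|^2$. The terms containing $H^\sigma-i\partial_t$ are controlled by Lemma 10. ∎

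### 6.4 Comparison with the cutoff-free vector

**Proposition 12.** $\|\Psi_t(h,g)-\Psi_t^{(n)}\|\le Cn^{-2}$.

*Proof. Step 1: the dressed particles.* Put $\hat b_c[x]=(f^\sigma_{j,u_c}e^{-ik\cdot x_j})_j\in\mathfrak h^N$ and
$$Z_c=e^{it\Lambda_c}W(-\hat b_c[x])X_c=\mathcal U\Big[h_c\,e^{-it(\mathcal E_\sigma-\Lambda_c)}\bigotimes_jW(-f^\sigma_{j,u_c})\psi_{j,\sigma}(p_j)\Big].$$
Let $p\in\mathbf G_n\cap\operatorname{supp}h_c$, so that $|\nabla\mathcal E(p)-u_c|\le3\rho$. The gradient of $\Lambda_j-\Lambda_j^\sigma$ is $O(\sigma)$. So (5.12) gives
$$t|\mathcal E_\sigma(p)-\Lambda_c-\mathcal E(p)|\le Ct\big(\sqrt M\sigma^{3/2}+\sigma\rho\big)\le Cn\rho .$$
The norms of $f^\sigma_{j,u}$ and $\nabla_uf^\sigma_{j,u}$ are $O(\sqrt n)$. So (3.2), (5.1) and (5.11) give
$$\|W(-f^\sigma_{j,u_c})\psi_{j,\sigma}(p_j)-\phi_j(p_j)\|\le Cn\rho .$$
Hence $\mathcal U^{-1}(Y_th-\sum_cZ_c)$ has pointwise norm at most $Cn\rho|h|$ on $\mathbf G_n$, and at most $2|h|$ elsewhere. By (6.1), its norm is $O(n^{-2})$.

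Since $\|Z_c(x)\|=\|X_c(x)\|$ for every $x$, Lemma 9 allows us to insert the cutoffs:
$$Y_th=\sum_c\vartheta_cZ_c+O(n^{-2}).\tag{6.11}$$

*Step 2: merging the fields.* Let $Q=\bigoplus_j(1-\Pi_j)$. By (6.8), for $x\in\operatorname{supp}\vartheta_c$ we have $I_xQ=J_tQ$ and $I_x^*I_xQ=Q$. So (3.3) gives
$$\Gamma(I_x)\,W(-Q\hat b_c[x])\,\Gamma(Q)=W(-I_xQ\hat b_c[x])\,\Gamma(J_t)\,\Gamma(Q).$$
By (3.3) and (6.5), $(1-\Gamma(Q))X_c$ is negligible. By (6.6), so are $\hat b_c[x]-Q\hat b_c[x]$ and $b_c[x]-I_xQ\hat b_c[x]$. Using (3.2) and (6.4), we obtain
$$\vartheta_c\,\Gamma(I_x)\,W(-\hat b_c[x])\,X_c=\vartheta_c\,W(-b_c[x])\,\Gamma(J_t)\,X_c+O(n^{-\infty}).$$
Together with (6.11), this yields
$$\Psi_t(h,g)=\sum_c\mathcal C_{c,t}(x/t)\,\Gamma(J_t)\,\vartheta_cX_c+O(n^{-2}).\tag{6.12}$$

*Step 3: freezing the velocity.* Let $u=u_c$ and $|w-u|\le4\rho$. By (3.1), $\mathcal C_{c,t}(w)=e^{it\Lambda_c+i\Theta(w)}W(G(w))$, where
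$$G(w)=F_t(w)+g_t-b_c[tw],$$
$$\Theta(w)=\theta_t(w)-\operatorname{Im}\langle F_t(w),g_t\rangle+\operatorname{Im}\langle G(w),b_c[tw]\rangle .$$
Note that $G(u)=G_c$, and that $\|G_c\|+\|b_c[z]\|\le C\sqrt n$. Writing $w=(w^1,\dots,w^N)$, we have
$$G(w)-G_c=\sum_j\Big[(f_{j,w}-f_{j,u})\big(e^{-itk\cdot w^j}-e^{-it\omega}\big)+(1-\eta_\sigma)f_{j,u}\big(e^{-itk\cdot w^j}-e^{-itk\cdot u_j}\big)\Big].$$
Hence $\|G(w)-G_c\|\le C\rho(\sqrt n+\sigma t)\le Cn\rho$.

By (3.7), the first two terms of $\Theta$ change by at most $Cn\rho$ between $u$ and $w$. For the third term, (6.10) and (3.4) with $\mu=1$ give
$$|\nabla_z\langle G_c,b_c[z]\rangle|\le C(\sigma+t^{-1})\qquad(|z-tu|\le4\rho t).$$
So the third term changes by at most $\|G(w)-G_c\|\,\|b_c[tw]\|+C\sigma\rho t\le Cn^{3/2}\rho$.

Now (3.2) and (6.4) give
$$\big\|\big(\mathcal C_{c,t}(x/t)-\mathcal C_{c,t}(u_c)\big)\Gamma(J_t)\vartheta_cX_c\big\|\le Cn^{3/2}\rho\,\|h_c\| .$$
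Sum over $c$ using (6.7), and combine the result with (6.12). ∎

By Proposition 11, $e^{itH}\Psi_t^{(n)}$ varies by at most $Cn^{-2}$ over $[2^n,2^{n+1}]$. By Proposition 12, the same is true of $e^{itH}\Psi_t(h,g)$. Since $\sum_n n^{-2}<\infty$, the limit of $e^{itH}\Psi_t(h,g)$ exists for the $h$ and $g$ considered in this section.

## 7. End of the proof of Theorem 2

We first record two facts, valid for every $h\in L^2(\mathbf S)$.

**(A) Asymptotic velocity.** For bounded continuous $\varphi$,
$$\varphi(x/t)Y_th-Y_t\big(\varphi(\nabla\mathcal E)h\big)\to0 .$$
Indeed, translations are continuous in $L^2$ and $\mathcal E$ is differentiable almost everywhere. So $e^{it\mathcal E}\mathcal U^{-1}e^{iq\cdot x/t}\,\mathcal Ue^{-it\mathcal E}\to e^{iq\cdot\nabla\mathcal E}$ strongly, for each $q$. Strong convergence of these unitary groups implies strong convergence of bounded continuous functions of their generators.

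By (4.3), $\nabla\mathcal E(p)\in\mathcal O$ for almost every $p\in\mathbf S$. Thus for large $t$ we may restrict $x/t$ to a compact subset of $\mathcal O$, with an arbitrarily small error.

**(B) Tightness.** Let $Q_R=\bigoplus_j1_{|y-x_j|\le R}$. Then
$$1_{\mathcal N\le L}\,\Gamma(Q_R)\,Y_th\to Y_th\qquad(L,R\to\infty),$$
uniformly in $t$. Indeed, under $\mathcal U$ these projections become fixed projections on $\mathcal F^{\otimes N}$ that increase to the identity.

**Existence in general.** The operator $\Gamma(I_x)$ is a contraction that preserves photon number. By (B) and (3.2), $\Psi_t(h,g)$ is therefore continuous in $g\in\mathfrak h$, uniformly in $t$. It is also linear and contractive in $h$. So the convergence proved in Section 6 extends to all $h$ and $g$.

**Isometry.** Since $D_t$ is unitary, by (3.1) it suffices to show that
$$\langle\Gamma(I_x)Y_th',\,W(g_t)\,\Gamma(I_x)Y_th\rangle\to\langle h',h\rangle\,e^{-\|g\|^2/2}.\tag{7.1}$$
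By continuity we may take $g\in C_c^\infty(\mathbb R^3\setminus\{0\})$. By (B), we may insert $1_{\mathcal N\le L}\Gamma(Q_R)$ in front of $Y_th$ and $Y_th'$. By (A), we may then restrict to the region where $|x_i-x_j|>2R$ for all $i\ne j$.

In this region $\Gamma(I_x)$ is isometric on the range of $\Gamma(Q_R)$. It maps that range to vectors whose photons all lie in $\mathcal B=\bigcup_jB(x_j,R)$. Between such vectors, $W(g_t)$ acts as
$$e^{-\|(1-1_{\mathcal B})g_t\|^2/2}\;W(1_{\mathcal B}\,g_t).$$
The free wave $g_t$ tends to zero uniformly in position space. So $\|1_{\mathcal B}\,g_t\|\to0$ uniformly in $x$, and (7.1) follows from (3.2).

The vectors $h\otimes W(g)\Omega$ are total in $L^2(\mathbf S;\mathcal F)$, and $\mathcal W^+$ preserves their scalar products. Hence $\mathcal W^+$ extends uniquely to a linear isometry. It suffices to check (i)–(iii) on these vectors.

**Proof of (i).** This follows from (A), because $\varphi(x/t)$ commutes with $D_t(x/t)W(g_t)\Gamma(I_x)$.

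For (ii) and (iii) we need an extension of the defining limit. Let $\gamma:\mathcal O\to\mathbb C$ be bounded and continuous, and let $\mathsf g:\mathcal O\to\mathfrak h$ be continuous. Extend both by zero, and write $w=x/t$. Then
$$e^{itH}\gamma(w)\,D_t(w)\,W(\mathsf g(w)_t)\,\Gamma(I_x)Y_th\to\mathcal W^+\big[h\,\gamma(u)\,W(\mathsf g(u))\Omega\big].\tag{7.2}$$
To see this, use (A) and (B) to restrict $w$ to a compact set and to bound the photon number. Take a fine continuous partition of unity $\{\varphi_m\}$, with points $w_m\in\operatorname{supp}\varphi_m$. By (3.2), $W(\mathsf g(w)_t)$ is approximated by $\sum_m\varphi_m(w)W(\mathsf g(w_m)_t)$, uniformly in $t$. For each term of this sum, (7.2) follows from (i).

**Proof of (ii).** By (3.1),
$$W(g_t)D_t(w)=e^{-2i\operatorname{Im}\langle g_t,F_t(w)\rangle}D_t(w)W(g_t).$$
By (3.7), the phase tends to $e^{2i\operatorname{Im}\langle g,\mathbf f_w\rangle}$, locally uniformly on $\mathcal O$. Now apply (7.2).

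**Proof of (iii).** Put $h'=e^{-is\mathcal E+ia\cdot\sum_jp_j}h$ and $w'=(x_1+a,\dots,x_N+a)/(t+s)$. The maps $\mathcal U$ and $I_x$ are translation covariant. So
$$e^{ia\cdot P}\Psi_{t+s}(h,g)=e^{i\theta_{t+s}(w')}\,W\big(e^{ia\cdot k}F_{t+s}(w')\big)\,W\big((\tau g)_t\big)\,\Gamma(I_x)Y_th' .\tag{7.3}$$
The following estimates are locally uniform in $w\in\mathcal O$. Since $w'-w=O(1/t)$, (3.7) gives $\theta_{t+s}(w')-\theta_t(w)\to0$. With $d_w=(1-\tau)\mathbf f_w\in\mathfrak h$, we have in norm
$$e^{ia\cdot k}F_{t+s}(w')=\sum_jf_{j,w'}\big(e^{-ik\cdot x_j}-\tau e^{-it\omega}\big)=F_t(w)+(d_w)_t+O\big(t^{-1}\sqrt{\log t}\big).$$
By (3.4) with $\mu=1$,
$$\operatorname{Im}\langle F_t(w),(d_w)_t\rangle\to-\operatorname{Im}\int\mathbf f_w\,d_w\,dk=\int\mathbf f_w^2\operatorname{Im}\tau\,dk .$$
By (3.1), (3.2), (A) and (B), the right side of (7.3) therefore equals
$$e^{i\int\mathbf f_w^2\operatorname{Im}\tau\,dk}\,D_t(w)\,W\big((d_w)_t\big)\,W\big((\tau g)_t\big)\,\Gamma(I_x)Y_th'+o(1).$$

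Apply $e^{itH}$ and let $t\to\infty$. The left side of (7.3) gives $e^{-isH+ia\cdot P}\mathcal W^+(h\otimes W(g)\Omega)$. By (3.1) and (7.2), the right side gives
$$\mathcal W^+\Big[h'\,e^{i\int\mathbf f_u^2\operatorname{Im}\tau\,dk}\,W(d_u)\,W(\tau g)\Omega\Big].$$
Since $W(\tau g)\Omega=\Gamma(\tau)W(g)\Omega$, this is (iii). Theorem 2 is proved. ∎
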